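\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\eps}{\epsilon}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Card}{Card}

\begin{document}
\title{Quasisymmetric Rigidity of the Brownian Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The graph of one dimensional Brownian motion is known to be minimal for conformal dimension. We prove that it is quasisymmetrically rigid. Almost surely, the only quasisymmetric embedding of a subarc of the graph into the graph is the inclusion, and no subarc is quasisymmetric to a subarc of an independent copy. The same holds for fractional Brownian motion of every Hurst index $H$. It also holds for $\alpha$-H\"older embeddings with $\alpha>H$, and this threshold is sharp. For two Brownian motions coupled in an arbitrary way, we show that every quasisymmetry between their graphs is bi-Lipschitz. It consists of a Lipschitz change of the space variable together with the time change prescribed by quadratic variation. The proofs use the fact that a rough graph is made of nearly vertical strands which run very close to each other.
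\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Introduction}

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $F:X\to Y$ of metric spaces is \emph{$\eta$-quasisymmetric} if
\begin{equation}\label{qs}
d_Y(F(x),F(y))\le \eta(t)\, d_Y(F(x),F(z))\quad\text{whenever}\quad d_X(x,y)\le t\,d_X(x,z).
\end{equation}
It is \emph{quasisymmetric} if this holds for some $\eta$. Such maps may change sizes but must roughly keep shapes, see \cite{TV80,Hei01}. The two basic questions about a space are which other spaces are quasisymmetric to it, and which self-maps it has. We study both questions for the graph of Brownian motion.

\subsection{Conformal dimension and rigidity}
The best known quasisymmetric invariant is the conformal dimension, the infimum of the Hausdorff dimensions of all quasisymmetric images. Binder, Hakobyan and Li \cite{BHL23} proved that the Brownian graph almost surely has conformal dimension $3/2$, which is also its Hausdorff dimension. Miller and Tian \cite{MT26a,MT26b} later computed the conformal dimensions of the Brownian sphere and the Brownian tree. Cai, Li and Mesikepp \cite{CLM24} studied quasisymmetric uniformization of random fractals and showed, among other things, that no subarc of the Brownian graph is a quasiarc.

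An invariant which is almost surely constant cannot tell two samples apart, and it says little about the maps between them. For that one needs a rigidity theorem. The deterministic model is the theorem of Bonk and Merenkov \cite{BM13} that every quasisymmetric self-homeomorphism of the standard Sierpi\'nski carpet is an isometry. In the random setting, Miller and Tian \cite{MT26c} proved that the Brownian sphere has no nontrivial quasisymmetric automorphisms, and that two independent Brownian spheres are not equivalent. Both proofs use quasiconformal maps of the plane.

The Brownian graph is only an arc, so its topology allows a great deal of freedom. Nor does independence by itself prevent two one dimensional random objects from being equivalent. For instance, Basu and Sly \cite{BS14} showed that two independent Poisson processes on the line are roughly isometric.

\subsection{Main results}
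For a continuous function $w$ we write $\G(w)$ for its graph, with the Euclidean metric. A \emph{subarc} of $\G(w)$ is a set $\G(w,I)=\{(t,w(t)):t\in I\}$, where $I$ is a compact interval of positive length. We denote by $B$ the fractional Brownian motion on $[0,\infty)$ with Hurst index $H\in(0,1)$. This is the continuous centered Gaussian process with $B(0)=0$ and $\E|B(t)-B(s)|^2=|t-s|^{2H}$. For $H=1/2$ it is the standard Brownian motion $W$.

\begin{Theorem}\label{rigid}
Let $H\in(0,1)$ and let $B'$ be an independent copy of $B$. Almost surely,
\begin{enumerate}
\item every quasisymmetric embedding of a subarc of $\G(B)$ into $\G(B)$ is the inclusion;
\item no subarc of $\G(B')$ admits a quasisymmetric embedding into $\G(B)$.
\end{enumerate}
\end{Theorem}

Thus the quasisymmetry group of the Brownian graph is trivial, and its subarcs are pairwise inequivalent. There is also no deterministic model for any part of it. Indeed, a fixed arc which embedded quasisymmetrically into $\G(B)$ with positive probability would embed into both $\G(B)$ and $\G(B')$ with positive probability, contradicting (2).

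We deduce Theorem \ref{rigid} from a rigidity theorem for a much larger class of maps. Nothing is assumed in it about the inverse map beyond continuity.

\begin{Theorem}\label{holder}
Let $H\in(0,1)$ and $\alpha>H$.
\begin{enumerate}
\item Let $w$ be any fixed continuous function. Almost surely, no subarc of $\G(w)$ admits an $\alpha$-H\"older embedding into $\G(B)$.
\item Almost surely, every $\alpha$-H\"older embedding of a subarc of $\G(B)$ into $\G(B)$ is the inclusion.
\end{enumerate}
\end{Theorem}

Both statements fail for every $\alpha<H$, because the maps $(t,w(t))\mapsto(t+c,B(t+c))$ are then $\alpha$-H\"older on subarcs.

\subsection{Quasisymmetries between dependent paths}
Brownian paths which are not independent can have equivalent graphs. Brownian scaling gives one example, and It\^o's formula gives many nonlinear ones, see Section \ref{Conclusion}. Our third theorem describes all quasisymmetries between Brownian graphs. It is a statement about pairs of typical paths, so it applies to every coupling.

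\begin{Theorem}\label{bilip}
There is a set $\calW\subset C[0,\infty)$ of full Wiener measure with the following property. If $w,v\in\calW$ and $I=[t_0,t_1]$, then an embedding $F:\G(w,I)\to\G(v)$ is quasisymmetric if and only if it is bi-Lipschitz. In that case there is a Lipschitz function $\Psi:\R^2\to\R$ such that $\lambda(t)=\partial_y\Psi(t,w(t))$ exists for almost every $t\in I$, and
\begin{equation}\label{ito}
F(t,w(t))=\Big(c\pm\int_{t_0}^t\lambda(s)^2\,ds,\ \Psi(t,w(t))\Big),\qquad t\in I,
\end{equation}
for a constant $c$ and a fixed sign. If $F$ is $\eta$-quasisymmetric, there is $C$ depending only on $\eta$ such that $C^{-1}\le|\lambda|\le C$ almost everywhere and $F$ is $C$-bi-Lipschitz at all sufficiently small scales.
\end{Theorem}

The closest deterministic results concern spaces fibered by parallel lines. Dymarz \cite{Dym14} and Le Donne and Xie \cite{LX16} proved that quasisymmetries of various such spaces are bi-Lipschitz. K\"aenm\"aki, Ojala and Rossi \cite{KOR18} proved that quasisymmetries between horizontal self-affine carpets take a distance $r$ to a distance $r^{1+o(1)}$. The principle that parallel fibers constrain a quasisymmetry comes from these works, and Proposition \ref{almost} below is the analogue for rough graphs of the theorem of \cite{KOR18}. The Brownian graph contains no lines, and its shape degenerates at a dense set of exceptional times. Theorem \ref{bilip} gives a uniform bound at those times too.

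\subsection{Ideas of the proofs}
Over a time interval of length $T$ the Brownian graph has height about $\sqrt T$. Its strands are therefore much closer to each other than they are long. A quasisymmetry preserves this, and a packing argument shows that it nearly preserves the ratio of height to width. That ratio determines the scale, so the map is H\"older of every order less than one.

Now suppose that $F$ is $\alpha$-H\"older with $\alpha>1/2$. Two points of the above piece at the same height have images at distance $O(T^\alpha)$, which is much less than $\sqrt T$. Up to a small error and a time change, the target path is then a function $h(w)$ of the source path. On a well chosen interval, $h$ is described to relative accuracy $\delta$ by about $\delta^{-p}$ numbers, with $p<2$. But $h$ has to predict the heights of almost $\delta^{-2}$ local maxima of the target. A union bound shows that this is impossible.

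For Theorem \ref{bilip}, suppose that $F$ stretches time by a factor $\Lambda$ near some point. The parallel strands allow it to stretch space by at most $C\Lambda$. Both paths have the quadratic variation of Brownian motion, so $\Lambda\le C'\Lambda^2$. This bounds $\Lambda$ from below, and the same argument for $F^{-1}$ bounds it from above.

\subsection{Structure of the paper}
Section \ref{Preliminaries} fixes notation. Section \ref{Rough} is deterministic and shows that quasisymmetries between rough graphs are almost bi-Lipschitz. Section \ref{Gaussian} contains an estimate for maxima of fractional Brownian motion. Theorems \ref{rigid} and \ref{holder} are proved in Section \ref{Rigidity}. We construct the set $\calW$ in Section \ref{Paths} and prove Theorem \ref{bilip} in Section \ref{Bilip}. Section \ref{Conclusion} gives examples and open problems.

\section{Preliminaries}\label{Preliminaries}

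\subsection{Notation and definitions}
Intervals are compact and have positive length unless we say otherwise. The length of $J$ is $|J|$, and $2J$ is the concentric interval of twice the length. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. For a continuous function $w$ we put
\[
z_w(t)=(t,w(t)),\qquad \osc_w(J)=\max_Jw-\min_Jw .
\]
Every embedding $F:\G(w,I)\to\G(v)$ has the form
\begin{equation}\label{form}
F(z_w(t))=(g(t),u(t)),\qquad u=v\circ g,
\end{equation}
where $g$ is continuous and strictly monotone. The letters $g$ and $u$ always have this meaning.

An interval $J$ is a \emph{crossing} of $[y,y']$ by $w$ if $w(J)=[y,y']$ and $w|_J$ takes the values $y,y'$ only at the endpoints of $J$. Any interval whose image contains $[y,y']$ contains a crossing of $[y,y']$. Distinct crossings of $[y,y']$ have disjoint interiors.

Terms $o(1)$ in exponents tend to zero with the scale, uniformly in the position of the intervals involved. Their rate may depend on the functions and on the embedding.

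\subsection{Quasisymmetries}
The inverse of an $\eta$-quasisymmetric map is quasisymmetric, with a distortion function depending only on $\eta$. If the domain of $F$ is connected, there are $C\geq 1$ and $\omega\in(0,1]$, depending only on $\eta$, such that
\begin{equation}\label{power}
\frac1C\Big(\frac{\diam A}{\diam A'}\Big)^{1/\omega}\le\frac{\diam F(A)}{\diam F(A')}\le C\Big(\frac{\diam A}{\diam A'}\Big)^{\omega}
\end{equation}
for all bounded sets $A\subset A'$ of positive diameter. See \cite[Propositions 10.6, 10.8 and Theorem 11.3]{Hei01}. In particular, if two sets both have diameter comparable to that of their union, then their images have comparable diameters.

\subsection{Regular functions}
Let $0<H<1$. A continuous function $w$ on an interval $I$ is \emph{$H$-regular} if
\[
\osc_w(J)=|J|^{H+o(1)}\qquad\text{for } J\subset I,\ |J|\to0 .
\]
Then also $\diam\G(w,J)=|J|^{H+o(1)}$. A function on $[0,\infty)$ is $H$-regular if it is so on every compact interval. Regular functions have parallel strands everywhere.

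\begin{Lemma}\label{strands}
Let $w$ be $H$-regular on $I$ and let $\eps>0$. Every interval $J\subset I$ of sufficiently small length $T$ contains three intervals of length at least $T^{1+\eps}$, with disjoint interiors, whose images under $w$ share an interval of length $T^{H+\eps}$.
\end{Lemma}

\begin{proof}
Divide $J$ into $\lfloor T^{-\eps}\rfloor$ equal parts. The middle thirds of their images have length $T^{H(1+\eps)+o(1)}$ each. The sum of these lengths is $T^{H-\eps(1-H)+o(1)}$, which exceeds $2\osc_w(J)$. So three of the middle thirds have a common point $y$. The three corresponding images contain the interval of length $T^{H+\eps}$ centered at $y$.
\end{proof}

\section{Quasisymmetries between rough graphs}\label{Rough}

The following packing estimate holds for arbitrary continuous functions.

\begin{Lemma}\label{packing}
Let $F:\G(w,I)\to\G(v)$ be an $\eta$-quasisymmetric embedding. Let $J_0,J_1,J_2\subset J\subset I$ be intervals, the first three with disjoint interiors and with $J_0$ between $J_1$ and $J_2$. If $w(J_1)\cap w(J_2)$ contains an interval of length $d$, then
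\[
\frac d{|J|}\le C(\eta)\Big(\frac{|g(J)|}{|g(J_0)|}\Big)^2\Big(1+\frac{\osc_u(J_1)}{|g(J)|}\Big).
\]
\end{Lemma}

\begin{proof}
Choose $n\ge d/|J|$ levels $y_i\in w(J_1)\cap w(J_2)$ at mutual distances at least $|J|$. Choose $s_i\in J_1$ and $t_i\in J_2$ with $w(s_i)=w(t_i)=y_i$. For $i\ne j$ we have
\[
|z_w(s_i)-z_w(t_i)|\le|J|\le|z_w(s_i)-z_w(s_j)|.
\]
Hence, by \eqref{qs},
\[
|g(J_0)|\le|F(z_w(s_i))-F(z_w(t_i))|\le\eta(1)\,|F(z_w(s_i))-F(z_w(s_j))| .
\]
The $n$ points $F(z_w(s_i))$ are therefore $r$-separated, where $r=|g(J_0)|/\eta(1)$. They lie in a rectangle with sides $|g(J)|$ and $\osc_u(J_1)$. Comparing areas gives $n\le C(1+|g(J)|/r)(1+\osc_u(J_1)/r)$, and the lemma follows.
\end{proof}

\begin{Proposition}\label{almost}
Let $w$ be $H$-regular, let $v$ be $H'$-regular, and let $F:\G(w,I)\to\G(v)$ be a quasisymmetric embedding. Then $H=H'$,
\begin{equation}\label{almosteq}
|g(J)|=|J|^{1+o(1)}\qquad\text{and}\qquad|F(z)-F(z')|=|z-z'|^{1+o(1)} .
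\end{equation}
In particular, $F$ is $\alpha$-H\"older for every $\alpha<1$.
\end{Proposition}

\begin{proof}
Let $J\subset I$ be short, and put $T=|J|$ and $S=|g(J)|$. Regularity and \eqref{power}, with $A'=\G(w,I)$, show that $|\log S|\asymp|\log T|$. So factors $S^{o(1)}$ and $T^{o(1)}$ are interchangeable.

Fix $\eps>0$ and label the three intervals of Lemma \ref{strands} as $J_1,J_0,J_2$ from left to right. Since $|J_0|\ge T^{1+\eps}$, we have $\diam\G(w,J_0)\ge T^{\eps}\diam\G(w,J)$ for small $T$. By \eqref{power} and the regularity of $v$, it follows that $|g(J_0)|\ge T^{C\eps}S$, with $C$ independent of $\eps$. Lemma \ref{packing} now gives
\[
T^{H-1+\eps}\le T^{-2C\eps}S^{H'-1+o(1)} .
\]
As $\eps$ is arbitrary, $S^{1-H'}\le T^{1-H+o(1)}$. The same argument for $F^{-1}$ and the interval $g(J)$ gives the opposite inequality. Thus $S=T^{a+o(1)}$ with $a=(1-H)/(1-H')$. Dividing $I$ into $n$ equal parts, we get $|g(I)|=n^{1-a+o(1)}$. Hence $a=1$, which proves that $H=H'$ and the first formula.

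Let $z=z_w(t)$ and $z'$ be at a small distance $r$. Choose $J\subset I$ containing $t$ with $\diam\G(w,J)=r$. By \eqref{power},
\[
|F(z)-F(z')|\asymp\diam\G(v,g(J))=|J|^{H+o(1)}=r^{1+o(1)}.\qedhere
\]
\end{proof}

\section{Fractional Brownian motion and its maxima}\label{Gaussian}

We need to know that the maxima of $B$ over separated intervals cannot be predicted accurately. The proof uses the standard decomposition of a Gaussian process along finitely many Cameron--Martin directions.

\begin{Lemma}\label{density}
Let $U\subset[0,\infty)$ be compact. Let $K_1,\dots,K_N$ be intervals of length $\tau$ such that the intervals $2K_i$ are pairwise disjoint and lie in $(0,\infty)\setminus U$. Conditionally on $B|_U$, the vector $(\max_{K_i}B)_{i\le N}$ has a density bounded by $(C\tau^{-H})^N$, where $C=C(H)$.
\end{Lemma}

\begin{proof}
Let $\phi_i$ be translates and dilates of one smooth function, with $\phi_i=1$ on $K_i$ and $\phi_i=0$ outside $2K_i$. The spectral representation of $B$ says that
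\[
\E\Big|\sum_ja_jB(t_j)\Big|^2=c_H\int_\R\Big|\sum_ja_j(e^{\mathrm it_jx}-1)\Big|^2|x|^{-1-2H}\,dx .
\]
Since $\phi_i(0)=0$, we have $\phi_i(t)=\frac1{2\pi}\int(e^{\mathrm itx}-1)\hat\phi_i(x)\,dx$. By scaling, $\int|\hat\phi_i(x)|^2|x|^{1+2H}dx=C\tau^{-2H}$. The Cauchy--Schwarz inequality therefore shows that $B(t)\mapsto\phi_i(t)$ extends to a linear functional of norm at most $C\tau^{-H}$ on the Gaussian space of $B$. So this space contains variables $\xi_i$ with
\[
\E[\xi_iB(t)]=\phi_i(t)\ \text{ for all }t\ge0,\qquad\|\xi_i\|_2\le C\tau^{-H}.
\]
The covariance matrix $\Sigma$ of $\xi=(\xi_i)$ is invertible, because the $\phi_i$ are linearly independent. Put $\zeta=\Sigma^{-1}\xi$ and $\widetilde B=B-\sum_i\zeta_i\phi_i$. Then $\E[\xi_i\widetilde B(t)]=0$ for all $i$ and $t$, so $\widetilde B$ is independent of $\zeta$. Moreover $\widetilde B=B$ on $U$, and
\[
\max_{K_i}B=\zeta_i+\max_{K_i}\widetilde B .
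\]
The covariance of $\zeta$ is $\Sigma^{-1}$. Its density is thus at most $(\det\Sigma)^{1/2}$, which is at most $\prod_i\|\xi_i\|_2$ by Hadamard's inequality. This proves the bound conditionally on $\widetilde B$, and hence conditionally on $B|_U$.
\end{proof}

The next fact is well known. We include the proof since it takes only a few lines.

\begin{Lemma}\label{regular}
Almost surely, $B$ is $H$-regular.
\end{Lemma}

\begin{proof}
The upper bound on oscillations follows from Kolmogorov's continuity criterion. For the lower bound fix $\eps>0$ and an integer $N>2/\eps$. Let $J$ be a dyadic interval of length $T$. Apply Lemma \ref{density} to $N$ intervals of length $T/(4N)$ in $J$, with $U$ consisting of the left endpoint of $J$. We obtain $\mathbb P(\osc_B(J)\le T^{H+\eps})\le C_NT^{\eps N}$. These bounds are summable over the dyadic intervals in a bounded set. Every interval contains a dyadic interval of at least a quarter of its length, so the Borel--Cantelli lemma finishes the proof.
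\end{proof}

\section{The Brownian graph is rigid almost surely}\label{Rigidity}

In this section we fix exponents
\[
H<\beta<\alpha\le1,\qquad 0<\kappa<\alpha-\beta .
\]

\subsection{A small family of approximations}
We first show that, on suitable intervals, the second coordinate of any H\"older embedding is close to a function from a short list. The list depends only on the source graph.

\begin{Lemma}\label{list}
Let $w$ be continuous on $I$. There are finite families $\calF_n$, $n\ge1$, of triples $(J,\D,f)$, where $J\subset I$ is an interval of length at most $2^{-n}$, $2^{-\beta n}\le\D\le1$ and $f\in C(J)$, with the following properties.
\begin{enumerate}
\item $\Card\calF_n\le\exp(Cn2^{\kappa n/\beta})$, with $C$ independent of $n$.
\item Let $F$ be an $\alpha$-H\"older embedding of a subarc $\G(w,I_0)$ into the graph of an $H$-regular function. Then for infinitely many $n$ there is $(J,\D,f)\in\calF_n$ with $J\subset I_0$,
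\begin{equation}\label{approx}
\D\le\osc_u(J)\le2\D\qquad\text{and}\qquad\max_J|u-f|\le2^{-\kappa n}\D .
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $T=2^{-n}$. Let $\calF_n$ consist of all triples $(J,\D,h\circ w)$ of the following kind.
\begin{itemize}
\item $J$ is a crossing of an interval with endpoints in $T\Z$, and $T/2<|J|\le T$.
\item $\D\in[T^\beta,1]$ is a power of two. We put $\theta=T^\kappa\D$.
\item $h$ is defined on $w(J)$ and is linear between consecutive points of $T\Z$. Its values at these points lie in $\frac\theta4\Z\cap[-n,n]$, and they change at most $(16T^{-\kappa})^{1/\beta}$ times as the points are listed in order.
\end{itemize}
There are $O(T^{-2})$ choices of $w(J)$, and each has $O(T^{-1})$ crossings longer than $T/2$. There are at most $n+1$ choices of $\D$. The first value of $h$, and the position and new value of each change, can each be chosen in at most $e^{Cn}$ ways. This proves (1).

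Now let $F$ be as in (2). For some $A$ we have
\begin{equation}\label{hold}
|u(s)-u(t)|\le A\big(|s-t|+|w(s)-w(t)|\big)^\alpha,\qquad s,t\in I_0 .
\end{equation}

\emph{Step 1: an interval on which $u$ has controlled variation.}
Dividing $I_0$ into equal parts, we find arbitrarily short intervals $J_0\subset I_0$ with $|g(J_0)|/|J_0|\ge|g(I_0)|/|I_0|$. The estimates below hold when $J_0$ is short enough. Since the target is $H$-regular and $\beta>H$, we have $\osc_u(J_0)\ge100|J_0|^\beta$. By \eqref{hold}, this forces $\osc_w(J_0)>0$. For $J\subset J_0$ put
\[
\nu(J)=\frac{|J|}{|J_0|}+\frac{\osc_w(J)}{\osc_w(J_0)} .
\]
The ratio $\osc_u(J)/\nu(J)^\beta$ is continuous in the endpoints of $J$. By \eqref{hold}, it tends to zero as $|J|\to0$. So it attains its maximum at some interval $J_1\subset J_0$. Let $D=\osc_u(J_1)$. As $\nu(J_0)=2$,
\begin{equation}\label{Dlarge}
D\ge\osc_u(J_0)\big(\nu(J_1)/2\big)^\beta\ge50|J_1|^\beta .
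\end{equation}
Suppose that intervals $L_i\subset J_1$ have disjoint interiors, and that so do their images $w(L_i)$. Then $\sum_i\nu(L_i)\le\nu(J_1)$, and the maximality of $J_1$ gives
\begin{equation}\label{variation}
\sum_i\osc_u(L_i)^{1/\beta}\le D^{1/\beta}.
\end{equation}

\emph{Step 2: the choice of $J$ and $\D$.}
Define $n_1$ by $2^{-n_1-1}<|J_1|\le2^{-n_1}$. Take $s,t\in J_1$ with $|u(s)-u(t)|=D$ and $w(s)\le w(t)$. By \eqref{hold} and \eqref{Dlarge}, $w(t)-w(s)>10|J_1|$. Round $w(s)$ up and $w(t)$ down to points $y<y'$ of $2^{-n_1}\Z$, and let $J\subset J_1$ be a crossing of $[y,y']$. The values of $u$ at the endpoints of $J$ are within $A(3|J_1|)^\alpha\le D/4$ of $u(s)$ and $u(t)$. Hence $\osc_u(J)\ge D/2$.

Define $n\ge n_1$ and $T=2^{-n}$ by $T/2<|J|\le T$. Then $y,y'\in T\Z$, and $n\to\infty$ as $|J_0|\to0$. Let $\D$ be the power of two with $\D\le\osc_u(J)<2\D$. Then $D\le4\D$ and $\D\le1$, and \eqref{Dlarge} gives $\D\ge T^\beta$.

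\emph{Step 3: the choice of $h$.}
List the points of $T\Z\cap w(J)$ as $y_0,y_1,\dots$ in the direction of the crossing. Let $t_j$ be the first time in $J$ at which $w=y_j$, so that $t_0<t_1<\cdots$. Since $\theta\ge T^{\kappa+\beta}$ and $\kappa+\beta<\alpha$, \eqref{hold} gives
\begin{equation}\label{samelevel}
|u(t)-u(t_j)|\le\theta/16\qquad\text{if }t\in J\text{ and }|w(t)-y_j|\le T .
\end{equation}
Put $j_0=0$. As long as possible, let $j_{i+1}$ be the first $j>j_i$ with $|u(t_j)-u(t_{j_i})|>\theta/2$. The interval $[t_{j_i},t_{j_{i+1}}]$ contains a crossing $L_i$ of the interval between $y_{j_i}$ and $y_{j_{i+1}}$, and $\osc_u(L_i)\ge\theta/4$ by \eqref{samelevel}. By \eqref{variation}, there are at most $(4D/\theta)^{1/\beta}\le(16T^{-\kappa})^{1/\beta}$ such crossings.

For each $j$ take the largest $j_i\le j$, and let $h(y_j)$ be a point of $\frac\theta4\Z$ nearest to $u(t_{j_i})$. Extend $h$ linearly. Since $u$ is bounded and $n$ is large, $(J,\D,h\circ w)\in\calF_n$. We have $|h(y_j)-u(t_j)|\le5\theta/8$, so \eqref{samelevel} gives $|u-h\circ w|\le\theta$ on $J$.
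\end{proof}

\subsection{The peaks cannot be matched}
An interval $P$ is a \emph{$\sigma$-peak} of a function $f$ if $\max_Pf$ exceeds the values of $f$ at both endpoints of $P$ by at least $\sigma$. We call $\max_Pf$ the \emph{height} of the peak. By Lemma \ref{strands}, if $f$ is $H$-regular and $\eps>0$, then
\begin{equation}\label{peaks}
\text{every interval of small length $\ell$ contains an $\ell^{H+\eps}$-peak of $f$.}
\end{equation}

\begin{Proposition}\label{noembedding}
Let $w$ be a fixed continuous function on $I$. Let $V$ be a random continuous function on an interval $I'$ which is almost surely $H$-regular. Suppose there are $C,\tau_0>0$ such that $(\max_{K_i}V)_{i\le N}$ has a density bounded by $(C\tau^{-H})^N$ whenever $K_1,\dots,K_N\subset I'$ are dyadic intervals of length $\tau\le\tau_0$ with the $2K_i$ pairwise disjoint. Then almost surely no subarc of $\G(w,I)$ admits an $\alpha$-H\"older embedding into $\G(V,I')$.
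\end{Proposition}

\begin{proof}
Since $\beta>H$, we can choose $\gamma\in(0,\kappa)$ so small that $a=(\kappa-\gamma)/H$ satisfies
\begin{equation}\label{gap}
a-\gamma/8>\kappa/\beta .
\end{equation}
For $(J,\D,f)\in\calF_n$ and $T=2^{-n}$ put
\[
\theta=T^\kappa\D,\qquad\sigma=T^{\kappa-\gamma}\D,\qquad N=\lceil T^{-a+\gamma/8}\rceil,\qquad M=\lceil T^{-a-\gamma/4}\rceil .
\]
Let $\tau$ be the power of two with $\tau\le T^{\gamma/8}\sigma^{1/H}<2\tau$. Note that $\sigma^{1/H}=T^a\D^{1/H}$, and that $\sigma$ and $\tau$ are bounded below by fixed powers of $T$.

If $f$ does not have $N$ $\sigma$-peaks with disjoint interiors, we discard the triple. Otherwise we fix such peaks $P_1,\dots,P_N$, listed from left to right, with heights $m_1,\dots,m_N$. These choices do not depend on $V$. We say that the triple is \emph{matched} if there are dyadic intervals $K_1,\dots,K_N\subset I'$ of length $\tau$ such that
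\begin{itemize}
\item they are in increasing or in decreasing order, and the $2K_i$ are pairwise disjoint;
\item they all lie in an interval of length $M\tau$;
\item $|\max_{K_i}V-m_i|\le\theta$ for every $i$.
\end{itemize}
The number of sequences with the first two properties is at most
\[
\frac{2|I'|}{\tau}\binom MN\le T^{-C}\big(CT^{-3\gamma/8}\big)^N .
\]
For large $n$, each of them has the third property with probability at most $(C\theta\tau^{-H})^N\le(CT^{7\gamma/8})^N$. So a given triple is matched with probability at most $T^{-C}(CT^{\gamma/2})^N\le e^{-N}$. By \eqref{gap} and Lemma \ref{list}(1), $\Card\calF_n\le e^{N/2}$ for large $n$. The Borel--Cantelli lemma shows that, almost surely, no triple of $\calF_n$ is matched once $n$ is large.

Now suppose that $V$ is $H$-regular and that an $\alpha$-H\"older embedding exists. We claim that a triple satisfying \eqref{approx} is matched if $n$ is large. By Lemma \ref{list}(2), this will complete the proof.

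By regularity and \eqref{approx}, $|g(J)|=\D^{1/H}T^{o(1)}$. Divide $g(J)$ into $N$ equal parts. Each has length $\sigma^{1/H}T^{-\gamma/8+o(1)}$. By \eqref{peaks} with a small enough $\eps$, each contains a $2\sigma$-peak of $V$. The preimages of these peaks under $g$ are $2\sigma$-peaks of $u$. They are $\sigma$-peaks of $f$, since $|u-f|\le\theta=T^\gamma\sigma$. So the triple was not discarded.

In the other direction, each $g(P_i)$ is a $\sigma/2$-peak of $V$ whose height is within $\theta$ of $m_i$. Let $x_i$ be a point where $V$ attains its maximum over $g(P_i)$. By regularity, the distance from $x_i$ to either endpoint of $g(P_i)$ is at least $\sigma^{1/H}T^{o(1)}>2\tau$. Let $K_i$ be a dyadic interval of length $\tau$ containing $x_i$. Then $2K_i$ lies in the interior of $g(P_i)$, and $\max_{K_i}V=V(x_i)$. This gives the first and third properties. The second holds because $|g(J)|=\tau T^{-a-\gamma/8+o(1)}\le M\tau$.
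\end{proof}

\subsection{Proofs of Theorems \ref{holder} and \ref{rigid}}
Given intervals $I$ and $I'$, consider the set of pairs $(w,v)\in C(I)\times C(I')$ such that $\G(w,I)$ has an $\alpha$-H\"older embedding into $\G(v,I')$. It is the projection of a Borel set of triples $(w,v,g)$. Hence it is analytic, and so universally measurable. This justifies the conditioning below.

\begin{proof}[Proof of Theorem \ref{holder}]
We may assume that $\alpha\le1$. After restriction to a smaller subarc, any embedding into $\G(B)$ takes values in $\G(B,I')$ for an interval $I'\subset(0,\infty)$ with rational endpoints. By Lemmas \ref{density} and \ref{regular}, Proposition \ref{noembedding} applies to $V=B|_{I'}$. This proves (1).

If an embedding as in (2) is not the inclusion, then $g(t)\ne t$ for some $t$. So there are disjoint intervals $I,I'\subset(0,\infty)$ with rational endpoints such that $g$ is defined on $I$ and $g(I)\subset I'$. Fix such a pair and condition on $B|_I=w$. There are only countably many systems of dyadic intervals. Hence Lemma \ref{density} with $U=I$ and Lemma \ref{regular} show that, for almost every $w$, the conditional law of $B|_{I'}$ satisfies the hypotheses of Proposition \ref{noembedding}. So almost surely there is no $\alpha$-H\"older embedding of $\G(B,I)$ into $\G(B,I')$. A countable union over $I$ and $I'$ proves (2).
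\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Fix $\alpha\in(H,1)$. By Lemma \ref{regular} and Proposition \ref{almost}, almost surely all the embeddings in question are $\alpha$-H\"older. So (1) follows from Theorem \ref{holder}(2). After conditioning on $B'$, (2) follows from Theorem \ref{holder}(1).
\end{proof}

\section{Typical Brownian paths}\label{Paths}

From now on $H=1/2$. The set $\calW$ will be defined in terms of four notions, which we introduce for a $1/2$-regular function $w$ on $[0,\infty)$.

\emph{Covering numbers.} Let $N_w(J,\delta)$ be the least number of subintervals of $J$, each with $w$-oscillation at most $\delta$, that cover $J$.

\emph{Flanked scales.} A time $t$ is \emph{flanked at scale $T\le t/2$} if
\[
w([t-T,t+T])\subset w([t-2T,t-T])\cap w([t+T,t+2T]).
\]

\emph{Repeated steps.} Let $\delta=2^{-12n}$ and $\rho=\delta^{2/3}=2^{-8n}$. For $s\ge0$ let $s'$ be the first time after $s$ at which $|w-w(s)|=\rho$, and put $J_n(s)=[s,s']$. For $s$ in a bounded set and large $n$, this interval exists and has length $\delta^{4/3+o(1)}$. Divide the interval between $w(s)$ and $w(s')$ into $\rho/\delta$ intervals of length $\delta$, called the \emph{steps} of $J_n(s)$. A step is \emph{repeated} if $J_n(s)$ contains two crossings of it at distance at least $\delta^{7/4}$ from each other.

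\emph{Occupation times.} We use two grids on the space axis, the half-open dyadic intervals and their translates by $1/3$. Let $\mu(J,R)$ be the Lebesgue measure of $\{t\in J:w(t)\in R\}$. For either grid and positive integers $b,n,m$ put
\[
e_{n,m}=\sum_J\sum_R\sum_{R'\subset R}\big|\mu(J,R')-2^{-m}\mu(J,R)\big| .
\]
Here $J$ runs over the dyadic intervals of length $2^{-\lfloor3n/2\rfloor}$ in $[0,b]$, while $R$ and $R'$ run over the cells of the grid of lengths $2^{-n}$ and $2^{-n-m}$.

\begin{Proposition}\label{typical}
There are absolute constants $C_0,p_0>0$ such that almost every Brownian path $w$ has the following properties for every positive integer $b$.
\begin{enumerate}
\item[(W1)] The function $w$ is $1/2$-regular.
\item[(W2)] If $J\subset[0,b]$ is short enough and $0<\delta\le|J|^{3/5}$, then
\[
C_0^{-1}|J|/\delta^2\le N_w(J,\delta)\le C_0|J|/\delta^2 .
\]
\item[(W3)] For almost every $t$, the set of $k\in\mathbb N$ such that $t$ is flanked at scale $2^{-k}$ has density $p_0$, and
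\[
\limsup_{s\to t}\frac{|w(s)-w(t)|}{\sqrt{2|s-t|\log\log(1/|s-t|)}}=1 .
\]
\item[(W4)] For all large $n$, with $\delta=2^{-12n}$, and all $s\in\delta^2\Z\cap[0,b]$, the proportion of steps of $J_n(s)$ which are not repeated is at most $2\delta^{1/24}$.
\item[(W5)] For both grids and every $m$, we have $\sum_ne_{n,m}<\infty$.
\end{enumerate}
\end{Proposition}

We define $\calW$ to be the set of continuous functions with these properties.

\begin{proof}
Property (W1) is Lemma \ref{regular}.

\emph{Proof of} (W2). Let $\delta$ be a power of two, and tile the time axis by intervals $Q_i$ of length $\delta^2$. Put $Y_i=N_W(Q_i,\delta)$, and let $Z_i$ be the indicator of the event $\osc_W(Q_i)>\delta$. The pairs $(Y_i,Z_i)$ are independent, their common law does not depend on $\delta$, and $\E Z_i>0$. The successive times at which $W$ has moved by $\delta/2$ cut $Q_i$ into pieces of oscillation at most $\delta$. The gaps between these times are positive, independent and identically distributed, so $Y_i$ has an exponential tail.

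By Chernoff's bound, a block of $m$ consecutive tiles satisfies $\sum Y_i\le Cm$ and $\sum Z_i\ge cm$, except with probability at most $2e^{-cm}$. By the Borel--Cantelli lemma, almost surely this holds for all small dyadic $\delta$ and all blocks in $[0,b+1]$ with $m\ge\delta^{-1/4}$.

Now $N_W(J,\delta)$ is at most the sum of $Y_i$ over the tiles meeting $J$. It is at least half the sum of $Z_i$ over the tiles inside $J$, because a tile with $Z_i=1$ must contain an endpoint of a covering interval in its interior. The condition $\delta\le|J|^{3/5}$ gives $|J|/\delta^2\ge\delta^{-1/3}$, so these blocks are long enough. For general $\delta$ we compare with the two nearest powers of two.

\emph{Proof of} (W3). Let $p_0$ be the probability that $0$ is flanked at scale $1$ for a two-sided Brownian motion $X$. It is positive. Indeed, the event contains a uniform neighborhood of any path that vanishes on $[-1,1]$ and takes both signs on each of $[-2,-1]$ and $[1,2]$. The scaling $X\mapsto\sqrt2X(\cdot/2)$ preserves the law of $X$. It is mixing, since $X$ is Gaussian and correlations between distant scales tend to zero. Birkhoff's theorem gives the first assertion almost surely for each fixed $t>0$. For fixed $t$ the second assertion is the law of the iterated logarithm, see \cite[Chapter 5]{MP10}. Fubini's theorem completes the proof.

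\emph{Proof of} (W4). Put $\sigma=2^{-10n}$ and $\sigma'=2^{-9n}$. Fix $s$ and a sign, and let $X(t)=\pm(W(s+t)-W(s))$. Call $j\in\{1,\dots,\rho/\delta\}$ \emph{bad} if, after first hitting $j\delta+\sigma$, the path $X$ hits $j\delta+\sigma'$ before $(j-1)\delta$. This has probability $(\sigma+\delta)/(\sigma'+\delta)\le2^{1-n}$. The event depends only on the increments of $X$ between its first visits to $j\delta$ and to $j\delta+\sigma'$. By the strong Markov property, these events are independent within each residue class modulo $\sigma'/\delta$.

A class has $\rho/\sigma'=2^n$ members. So it contains $k=\lceil2^{n/2}\rceil$ or more bad indices with probability at most $2^k/k!$. There are at most $e^{Cn}$ choices of $s$, of the sign and of the class. Hence almost surely, for large $n$, the proportion of bad indices is always at most $2^{-n/2}$.

Choose the sign so that $X(s'-s)=\rho$. Suppose that $j$ is not bad and that $j\delta+\sigma'\le\rho$. Then, before time $s'-s$, the path $X$ crosses $[(j-1)\delta,j\delta]$ upwards, goes on to $j\delta+\sigma$, and crosses the same interval downwards. By (W1), the time between the two crossings is at least $\sigma^{2+o(1)}=\delta^{5/3+o(1)}\ge\delta^{7/4}$. So the $j$-th step is repeated. The remaining steps have proportion at most $2^{-n/2}+2^{-n}\le2\delta^{1/24}$.

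\emph{Proof of} (W5). Let $\delta=2^{-n}$. A term of $e_{n,m}$ is the absolute value of $\int_J\psi(W(t))\,dt$, where $\psi=\chi_{R'}-2^{-m}\chi_R$. Since $|\psi|\le\chi_R$ and $\int\psi=0$, we have $|\E\psi(x+W(r))|\le\min(1,C\delta^2/r)$ for all $x$. The Markov property gives
\[
\E\Big(\int_J\psi(W(t))\,dt\Big)^2\le2\,\E\mu(J,R)\int_0^1\min(1,C\delta^2/r)\,dr\le Cn\delta^2\,\E\mu(J,R).
\]
So the sum of the squares of the terms has expectation at most $C_{m,b}\,n\delta^2$. Almost surely this sum is at most $n^3\delta^2$ for large $n$. By (W1), each of the $O(\delta^{-3/2})$ intervals $J$ contributes at most $\delta^{-1/4-o(1)}$ nonzero terms. The Cauchy--Schwarz inequality now gives $e_{n,m}\le\delta^{1/8-o(1)}$.
\end{proof}

\section{Quasisymmetries of Brownian graphs are bi-Lipschitz}\label{Bilip}

This section is deterministic. We fix $w,v\in\calW$ and an $\eta$-quasisymmetric embedding $F:\G(w,I)\to\G(v)$. In the first two subsections all constants depend only on $\eta$, while the meaning of ``small'' may depend on $w$, $v$ and $F$. We will use \eqref{almosteq} often. In particular, it shows that
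\begin{equation}\label{level}
|u(s)-u(t)|\le T^{1-o(1)}\qquad\text{if } w(s)=w(t)\text{ and }|s-t|\le T .
\end{equation}

\subsection{The time change}
Two parallel strands bound the stretching of space by the stretching of time.

\begin{Lemma}\label{twins}
Let $\delta$ be small, and let $J_1,J_2\subset I$ be crossings of the same interval of length $\delta$. Suppose that their convex hull $G$ satisfies $\delta^{7/4}\le|G|\le\delta^{5/4}$. Then
\[
\osc_u(J_1)\le C\delta\,\frac{|g(G)|}{|G|}.
\]
\end{Lemma}

\begin{proof}
Both crossings have length $\delta^{2+o(1)}$, so the gap $J_0$ between them has length at least $|G|/2$. Put $\D=\osc_u(J_1)$. Then $\D=|g(J_1)|^{1/2+o(1)}=\delta^{1+o(1)}$. By \eqref{level}, both endpoints of $u(J_1)$ are within $\delta^{5/4-o(1)}\le\D/4$ of $u(J_2)$. So $u(J_1)\cap u(J_2)$ has length at least $\D/2$. Apply Lemma \ref{packing} to $F^{-1}$ and the intervals $g(J_0),g(J_1),g(J_2)\subset g(G)$. It gives
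\[
\frac{\D}{2|g(G)|}\le C\Big(1+\frac\delta{|G|}\Big)\le\frac{2C\delta}{|G|}.\qedhere
\]
\end{proof}

\begin{Proposition}\label{time}
For every interval $J\subset I$ we have $C^{-1}|J|\le|g(J)|\le C|J|$.
\end{Proposition}

\begin{proof}
Let $t$ be an interior point of $I$ at which $g$ is differentiable and (W3) holds for $w$. Put $G_k=[t-2^{-k},t+2^{-k}]$. For large $k$, the ratios $a_k=|g(G_{k-1})|/|g(G_k)|$ are defined and at least $1$. By \eqref{almosteq}, their product up to $k=n$ is $2^{n+o(n)}$. So the set of $k$ with $a_k>2^{2/p_0}$ has upper density at most $p_0/2$. Hence there are arbitrarily large $k$ such that $a_k\le2^{2/p_0}$ and $t$ is flanked at scale $T=2^{-k}$. For such $k$ put
\[
\Lambda=|g(G_k)|/|G_k|=T^{o(1)},\qquad\delta=T^{2/3}.
\]

Let $L\subset G_k$ satisfy $\osc_w(L)\le\delta$. Since $\osc_w(G_k)>\delta$, there is an interval $R$ of length $\delta$ with $w(L)\subset R\subset w(G_k)$. As $t$ is flanked, $R$ has crossings $J_1\subset[t-2T,t-T]$ and $J_2\subset[t+T,t+2T]$. Their convex hull lies between $G_k$ and $G_{k-1}$, and $T=\delta^{3/2}$. So Lemma \ref{twins} gives $\osc_u(J_1)\le C\Lambda\delta$. By \eqref{level},
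\[
\osc_u(L)\le\osc_u(J_1)+T^{1-o(1)}\le C_1\Lambda\delta .
\]
Therefore $N_v(g(G_k),C_1\Lambda\delta)\le N_w(G_k,\delta)$. Property (W2) applies to both sides, because $C_1\Lambda\delta=T^{2/3+o(1)}$ and $|g(G_k)|=T^{1+o(1)}$. We obtain
\[
\frac{\Lambda|G_k|}{C_0(C_1\Lambda\delta)^2}\le\frac{C_0|G_k|}{\delta^2},
\]
that is, $\Lambda\ge c=(C_0C_1)^{-2}$. Letting $k\to\infty$ gives $|g'(t)|\ge c$.

Since $g$ is monotone, $|g(J)|\ge\int_J|g'|\ge c|J|$ for every $J$. The same inequality for $F^{-1}$ gives the upper bound.
\end{proof}

\subsection{The Lipschitz bound}
To control $F$ at every point, including the exceptional times of $w$, we add up its increments over the steps of $J_n(s)$.

\begin{Proposition}\label{lipschitz}
If $z,z'\in\G(w,I)$ are close enough, then $|F(z)-F(z')|\le C|z-z'|$.
\end{Proposition}

\begin{proof}
Choose $n$ so that $\rho=2^{-8n}$ satisfies $|z-z'|\le\rho<2^8|z-z'|$, and let $\delta=2^{-12n}$. Choose an interval $L\subset I$ with $z\in\G(w,L)$ and $\osc_w(L)=4\rho$. Its length is $\delta^{4/3+o(1)}$. Let $s$ be the first point of $\delta^2\Z$ in $L$. The oscillation of $w$ on the part of $L$ before $s$ is less than $\rho$. So its oscillation on the rest of $L$ is at least $3\rho$, and $J_n(s)=[s,s']\subset L$.

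For each step $R_j$ of $J_n(s)$ choose a crossing $L_j\subset J_n(s)$ of $R_j$. If the step is repeated, let $L_j$ be one of the two crossings in the definition. Since $|J_n(s)|\le\delta^{5/4}$, Lemma \ref{twins} and Proposition \ref{time} then give $\osc_u(L_j)\le C\delta$. For the other steps, \eqref{almosteq} gives $\osc_u(L_j)\le\delta^{1-o(1)}$.

Crossings of consecutive steps have endpoints at a common level. By \eqref{level}, the values of $u$ at these endpoints differ by at most $\delta^{4/3-o(1)}\le\delta$. The same applies to $s$ and the first crossing, and to $s'$ and the last one. By (W4),
\[
|u(s')-u(s)|\le\sum_j\osc_u(L_j)+\Big(\frac\rho\delta+1\Big)\delta\le C\rho+2\delta^{1/24-o(1)}\rho+2\rho\le C'\rho .
\]
Also $|g(s')-g(s)|\le\rho$. So the image of $\{z_w(s),z_w(s')\}$ has diameter at most $(C'+1)\rho$. This pair, the pair $\{z,z'\}$ and their union all have diameter comparable to $\rho$. The proposition now follows from \eqref{power}.
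\end{proof}

\subsection{The vertical derivative}
The graph has zero area, so Rademacher's theorem says nothing about derivatives on it. We adapt the martingale proof of Lebesgue's differentiation theorem, using the familiar device of two dyadic grids shifted by $1/3$.

\begin{Lemma}\label{derivative}
Let $w\in\calW$ and let $\Psi:\R^2\to\R$ be Lipschitz. For almost every $t$, the function $\Psi(t,\cdot)$ is differentiable at $w(t)$.
\end{Lemma}

\begin{proof}
We may assume that $\Psi$ is $1$-Lipschitz. Fix a positive integer $b$, regard $[0,b]$ as a probability space, and fix one of the two grids. With $J$ and $R$ as in the definition of $e_{n,m}$, the sets $\{t\in J:w(t)\in R\}$ generate a $\sigma$-algebra $\mathcal A_n$. Up to null sets these $\sigma$-algebras increase with $n$.

Let $q(J,R)$ be the difference quotient of $\Psi(t_J,\cdot)$ over $R$, where $t_J$ is the left endpoint of $J$. Define $X_n=q(J,R)$ on the corresponding atom of $\mathcal A_n$. Then $|X_n|\le1$. Moving $t_J$ within $J$ changes a difference quotient over a cell of length $2^{-n-m}$ by at most $C_m2^{-n/2}$. Also, $q(J,R)$ is the average of $q(J,R')$ over the two halves $R'$ of $R$. Hence
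\[
\big\|\E(X_{n+1}-X_n\mid\mathcal A_n)\big\|_1\le C(e_{n,1}+2^{-n/2}),
\]
which is summable by (W5). So $X_n$ is the sum of an $L^1$-bounded martingale and the partial sums of a series that converges absolutely almost everywhere. It therefore converges almost everywhere to a limit $\lambda$. Summing the identity
\[
\|X_{n+1}-X_n\|_2^2=\|X_{n+1}\|_2^2-\|X_n\|_2^2-2\,\E\big[X_n\,\E(X_{n+1}-X_n\mid\mathcal A_n)\big]
\]
shows also that $\sum_n\|X_{n+1}-X_n\|_2^2<\infty$.

Fix $m$. On the atom given by $J$ and $R$, put $Y_n=\max_{R'}|q(J,R')-q(J,R)|$, where $R'\subset R$ has length $2^{-n-m}$. Bound $Y_n^2$ by the sum of the squares over $R'$, and replace $\mu(J,R)$ by $2^m\mu(J,R')$. This gives
\[
\|Y_n\|_2^2\le C_m\big(\|X_{n+m}-X_n\|_2^2+2^{-n}+e_{n,m}\big).
\]
The right side is summable, so $Y_n\to0$ almost everywhere. This holds for every $m$, and $\Psi$ is Lipschitz. Therefore, for almost every $t$,
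\begin{equation}\label{affine}
\Psi(t,y)-\Psi(t,w(t))=\lambda(t)(y-w(t))+o(2^{-n}),
\end{equation}
uniformly for $y$ in the cell of length $2^{-n}$ which contains $w(t)$.

At scale $2^{-n}$, endpoints of cells from different grids are at least $2^{-n}/3$ apart. So the two cells containing $w(t)$ overlap in length at least $2^{-n}/3$, and both grids give the same $\lambda(t)$. Moreover, every $y$ with $2^{-n}/6\le|y-w(t)|<2^{-n}/3$ lies in one of these two cells. Thus \eqref{affine} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{bilip}}
\begin{proof}
Bi-Lipschitz maps are quasisymmetric. Conversely, let $F$ be $\eta$-quasisymmetric. Proposition \ref{lipschitz}, applied to $F$ and to $F^{-1}$, shows that $F$ is $C(\eta)$-bi-Lipschitz at small scales. By compactness it is bi-Lipschitz.

Extend the second coordinate of $F$ to a Lipschitz function $\Psi$ on $\R^2$, so that $u(t)=\Psi(t,w(t))$. By Lemma \ref{derivative}, for almost every $t\in I$ the derivative $\lambda(t)=\partial_y\Psi(t,w(t))$ exists, and then
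\begin{equation}\label{expansion}
u(s)-u(t)=(\lambda(t)+o(1))(w(s)-w(t))+O(|s-t|)\qquad\text{as }s\to t .
\end{equation}
By Proposition \ref{time}, $g$ is bi-Lipschitz. So for almost every $t$ the derivative $g'(t)$ exists and is nonzero, and (W3) holds both for $w$ at $t$ and for $v$ at $g(t)$. For such $t$ consider
\[
\limsup_{s\to t}\frac{|u(s)-u(t)|}{\sqrt{2|s-t|\log\log(1/|s-t|)}} .
\]
By \eqref{expansion} it equals $|\lambda(t)|$. Since $u=v\circ g$, it also equals $|g'(t)|^{1/2}$. Hence $|g'|=\lambda^2$ almost everywhere, and integration gives \eqref{ito}. The bounds on $|\lambda|$ follow from Proposition \ref{time}.
\end{proof}

\section{Remarks and open problems}\label{Conclusion}

The maps in Theorem \ref{bilip} need not be affine. Let $h\in C^2(\R)$ satisfy $h(0)=0$, with $h'$, $1/h'$ and $h''$ bounded. Put
\[
g(t)=\int_0^th'(W(s))^2\,ds,\qquad V=h\circ W\circ g^{-1}.
\]
By It\^o's formula and the Dambis--Dubins--Schwarz theorem, $V$ is a Brownian motion with a bounded drift. By Girsanov's theorem, its law on each bounded time interval is absolutely continuous with respect to Wiener measure; see \cite{RY99} for these results. The conditions defining $\calW$ are local, so $V\in\calW$ almost surely. The map $(t,y)\mapsto(g(t),h(y))$ is bi-Lipschitz and takes $\G(W)$ onto $\G(V)$. It has $\lambda=h'\circ W$.

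On the other hand, absolute continuity of laws does not make the natural map between two graphs quasisymmetric. Let $f$ be absolutely continuous with $f(0)=0$ and $f'\in L^2$. Then $W+f\in\calW$ almost surely. If $(t,W(t))\mapsto(t,W(t)+f(t))$ is quasisymmetric over $[0,1]$, Theorem \ref{bilip} gives $|f(s)-f(t)|\le C|s-t|$ whenever $s,t\in[0,1]$ and $W(s)=W(t)$. By (W3), almost every $t$ is a limit of such times $s\ne t$. Hence this map is quasisymmetric exactly when $f$ is Lipschitz on $[0,1]$.

We have proved Theorem \ref{bilip} only for $H=1/2$, since Section \ref{Paths} uses the Markov property. For other indices, Proposition \ref{almost} shows that, under any coupling, quasisymmetries between fractional Brownian graphs preserve the Hurst index and the Hausdorff dimension of every subset. We expect the full statement to hold.

\begin{Conjecture}
Theorem \ref{bilip} holds for fractional Brownian motion of every index $H\in(0,1)$, with $\lambda^2$ in \eqref{ito} replaced by $|\lambda|^{1/H}$.
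\end{Conjecture}

Theorem \ref{holder} leaves open the critical exponent $\alpha=H$. Its proof also uses injectivity, to pass peaks back and forth between $u$ and the target path. We do not know whether there is a nonconstant Lipschitz map from one Brownian graph into an independent one.

\end{document}
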